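\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\Dsg}{\mathrm{D_{sg}}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\renewcommand{\t}[1]{\textnormal{#1}}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Perf}{per}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
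\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Exc}{Exc}

\begin{document}
\title[Non-Gorenstein points and 3-fold flops]{Derived Equivalences at Non-Gorenstein Points and Flops of Terminal 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Bridgeland and Chen, a flop of 3-folds with Gorenstein terminal singularities induces an equivalence of bounded derived categories of coherent sheaves. We determine what happens for terminal singularities of arbitrary index: a flop induces an equivalence if and only if the flopping curves avoid the non-Gorenstein points. More generally, if $X$ is a projective $\Q$-factorial terminal 3-fold which is not Gorenstein, then the projective varieties derived equivalent to $X$ are precisely those reached from $X$ by such flops. The main input holds in every dimension, namely that a derived equivalence is a local isomorphism around each isolated non-Gorenstein point. As an application, we give two birational minimal 3-folds of general type, with the same singularities, that are not derived equivalent.
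\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}

Birational minimal models of a 3-fold are connected by flops \cite{Kollar}, and a basic question in the homological study of the minimal model program is whether they have the same derived category. Bridgeland \cite{Bridgeland} proved this when they are smooth. Chen \cite{Chen} and Van den Bergh \cite{VdB} extended his theorem to Gorenstein terminal singularities. However, minimal models are very often not Gorenstein.

The known results in higher index change the category. Kawamata \cite{Kawamata} and Abramovich--Chen \cite{AC} replace a terminal 3-fold by its canonical covering stack, and prove that flops induce derived equivalences of these stacks. Recent noncommutative work also proceeds through the canonical cover \cite{Hirano}. To our knowledge, it has remained undecided which flops of higher index preserve the derived category $\Db(\coh X)$ of the variety itself.

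In this paper we show that none of them induces an equivalence. The reason is that an equivalence must send the skyscraper sheaf at an isolated non-Gorenstein point to a shifted skyscraper sheaf. This constraint is strong enough to classify all derived partners of a non-Gorenstein $\Q$-factorial terminal 3-fold, whatever its Kodaira dimension.

\subsection{Results on non-Gorenstein points}

For a closed point $x$ of a variety $X$, the \emph{Bass series} is
\[
I_x(t):=\sum_{j\geq 0}\dim_\C\Ext^j_{\O_{X,x}}(\C,\O_{X,x})\,t^j .
\]
It equals $t^{\dim X}$ if $x$ is a Gorenstein point, and has infinitely many non-zero terms otherwise. We write $N_X$ for the closed set of non-Gorenstein points.

\begin{thm}[=\ref{bass}]\label{bass_intro}
Let $P$ be the kernel of a Fourier--Mukai equivalence between projective varieties $X$ and $Y$. Then $I_x(t)=I_y(t)$ for every closed point $(x,y)\in\Supp P$.
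\end{thm}

This is a pointwise refinement of the theorem of Hern\'andez Ruip\'erez, L\'opez Mart\'in and Sancho de Salas \cite{HLS} that the Cohen--Macaulay and Gorenstein properties are derived invariant; see \cite{Lank} for the complete intersection property. Its use is that it bounds the support of the kernel.

\begin{thm}[=\ref{rigid}, \ref{crepant}]\label{rigid_intro}
Let $X$ and $Y$ be derived equivalent projective varieties.\\
\t{(1)} If $N_X$ has an isolated point, then $X$ and $Y$ are birational.\\
\t{(2)} If $N_X$ is finite and non-empty, then there is a birational map $g\colon X\dashrightarrow Y$ which maps a neighbourhood of $N_X$ isomorphically onto a neighbourhood of $N_Y$.\\
\t{(3)} If in \t{(2)} both varieties are normal and $\Q$-Gorenstein, and their Gorenstein loci have canonical singularities, then $g$ can be chosen to be crepant.
\end{thm}

The idea of locating points by means of the Serre functor is due to Bondal and Orlov \cite{BO}. It was adapted to birational geometry by Kawamata \cite{Kawamata}, and to singular schemes in \cite{Ballard,SS}. These arguments draw on positivity of $K_X$ or $-K_X$. In \ref{rigid_intro} no positivity is assumed, and its role is played by the infinite projective dimension of the dualizing complex. Both conclusions fail for smooth varieties, where derived equivalent 3-folds need not be birational \cite{BC}, and birational derived equivalent surfaces need not be $K$-equivalent \cite{Uehara}.

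\subsection{Results on terminal 3-folds}

At the Gorenstein singular points we use the singular derived category, through results of Hua--Keller \cite{HK} and Iyama--Wemyss \cite{IW}. Together with \ref{rigid_intro}, this controls all the singularities of a partner.

\begin{thm}[=\ref{sing}]\label{sing_intro}
Let $X$ be a projective terminal 3-fold, and let $Y$ be a projective variety derived equivalent to $X$. Then $Y$ is a terminal 3-fold, and there is a bijection between the singular points of $X$ and $Y$ which preserves the completed local rings. Moreover $Y$ is $\Q$-factorial if and only if $X$ is.
\end{thm}

We call a flop \emph{Gorenstein} if its flopping curves lie in the Gorenstein locus. The following is the main result.

\begin{thm}[=\ref{main}]\label{main_intro}
Let $X$ be a projective $\Q$-factorial terminal 3-fold which is not Gorenstein. For a projective variety $Y$, the following are equivalent.\\
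\t{(1)} $\Db(\coh X)\simeq\Db(\coh Y)$.\\
\t{(2)} $Y$ is a $\Q$-factorial terminal 3-fold, and there is a crepant birational map $X\dashrightarrow Y$ which is an open immersion on a neighbourhood of $N_X$.\\
\t{(3)} $Y$ is obtained from $X$ by a finite sequence of Gorenstein flops.
\end{thm}

The two sides of a flop can be abstractly isomorphic, so the statement for a single flop has to be made over the base of the contraction.

\begin{cor}[=\ref{oneflop}]\label{oneflop_intro}
Let $X\to Z\leftarrow X^+$ be a flop of projective $\Q$-factorial terminal 3-folds. There is a Fourier--Mukai equivalence between $X$ and $X^+$ with kernel supported on $X\times_ZX^+$ if and only if the flop is Gorenstein.
\end{cor}

\subsection{Application to minimal models}

In \S\ref{examplesection} we show that there may be no equivalence of any kind, even for the simplest non-Gorenstein singularities.

\begin{thm}[=\ref{example}]
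There are birational minimal 3-folds $X$ and $X^+$ of general type, each smooth apart from four points of type $\frac12(1,1,1)$, such that $\Db(\coh X)\not\simeq\Db(\coh X^+)$.
\end{thm}

\medskip
\noindent
{\bf Conventions.} We work over $\C$. Varieties are integral, points are closed, and $\O_x$ denotes the skyscraper sheaf at $x$. Equivalences are $\C$-linear and exact, and two varieties are \emph{derived equivalent} if their categories $\Db(\coh)$ are equivalent. We write $\D(X)$ for the unbounded derived category of quasi-coherent sheaves, $\Perf(X)$ for the perfect complexes, and $\DD_X:=\pi^!\C$ for the dualizing complex, where $\pi$ is the structure morphism.

A birational map $X\dashrightarrow Y$ of normal projective $\Q$-Gorenstein varieties is \emph{crepant} if the pullbacks of $K_X$ and $K_Y$ to a common resolution agree. Flopping contractions are projective of relative Picard number one, and a sequence of flops may be empty. Other terminology follows \cite{KM}. We use freely that terminal 3-fold singularities are isolated, and that the Gorenstein ones are exactly the isolated compound Du Val singularities, so in particular are hypersurfaces \cite{Reid}.

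\section{Preliminaries}

\subsection{Fourier--Mukai equivalences}

Let $X$ and $Y$ be projective varieties, and let $p_X,p_Y$ be the projections from $X\times Y$. For $P\in\Db(\coh X\times Y)$, we call
\[
\Phi_P:=\R p_{Y*}(P\Lotimes p_X^*(-))\colon\D(X)\to\D(Y)
\]
a \emph{Fourier--Mukai equivalence} if it is an equivalence. The results of this subsection are standard for smooth varieties (see \cite{Huybrechts}). We give proofs, since we will know nothing in advance about the singularities of $Y$.

\begin{prop}\label{kernel}
A Fourier--Mukai equivalence restricts to equivalences $\Perf(X)\simeq\Perf(Y)$ and $\Db(\coh X)\simeq\Db(\coh Y)$. Conversely, if $X$ and $Y$ are derived equivalent, then there is a Fourier--Mukai equivalence between them.
\end{prop}
\begin{proof}
The perfect complexes are the compact objects of $\D(X)$, and they generate it \cite{Neeman}. An object $F\in\D(X)$ lies in $\Db(\coh X)$ if and only if $\bigoplus_i\Hom(A,F[i])$ is finite dimensional for all $A\in\Perf(X)$. For the `if' part, push $F$ forward to a projective space and use Beilinson's tilting bundle. The first assertion follows.

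An equivalence $\Db(\coh X)\simeq\Db(\coh Y)$ restricts to perfect complexes, since these are the homologically finite objects \cite[1.11]{Orlov1}. By \cite[9.13]{LO}, this restriction is given by a kernel $P\in\D(X\times Y)$. The functor $\Phi_P$ preserves coproducts and is an equivalence on compact objects, so it is an equivalence. Finally,
\[
\Hom(A^\vee\boxtimes B,P[i])\cong\Hom(B,\Phi_P(A)[i])
\]
for perfect $A$ and $B$, and the objects $A^\vee\boxtimes B$ generate $\Perf(X\times Y)$ as a thick subcategory. Thus $P\in\Db(\coh X\times Y)$ by the criterion above.
\end{proof}

Given a Fourier--Mukai equivalence $\Phi=\Phi_P$, we always write
\[
W:=\Supp P,\qquad W_x:=\{y\mid(x,y)\in W\},\qquad W^y:=\{x\mid (x,y)\in W\}.
\]

\begin{lemma}\label{support}
We have $W_x=\Supp\Phi(\O_x)$ and $W^y=\Supp\Phi^{-1}(\O_y)$. These sets are non-empty and connected.
\end{lemma}
\begin{proof}
The complex $\Phi(\O_x)$ is the derived restriction of $P$ to $\{x\}\times Y$, so the first equality follows from Nakayama's lemma. For a bounded coherent complex $E$ and a point $z$, each of the conditions $\Hom^*(E,\O_z)\neq0$ and $\Hom^*(\O_z,E)\neq 0$ is equivalent to $z\in\Supp E$. Hence the second equality follows from $\Hom^*(\Phi\O_x,\O_y)\cong\Hom^*(\O_x,\Phi^{-1}\O_y)$. Both objects are indecomposable, so their supports are non-empty and connected.
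\end{proof}

\begin{lemma}\label{localiso}
Suppose that $W^y=\{x\}$. Then there are an open neighbourhood $U$ of $x$, an open immersion $g\colon U\to Y$ with $g(x)=y$, and $m\in\mathbb{Z}$, such that $\Phi(\O_u)\cong\O_{g(u)}[m]$ for all $u\in U$.
\end{lemma}
\begin{proof}
The object $G:=\Phi^{-1}(\O_y)$ is supported at $x$, has no negative self-extensions, and satisfies $\End(G)=\C$. Let $\cH^a$ and $\cH^b$ be its lowest and highest non-zero cohomology sheaves. They have finite length, so there is a non-zero map $\cH^b\twoheadrightarrow\O_x\hookrightarrow\cH^a$. The composite $G[b]\to\cH^b\to\cH^a\to G[a]$ is non-zero, hence $a=b$ and the composite is invertible. Thus $G$ is a shift of $\O_x$. After shifting $P$, we may assume that $\Phi(\O_x)\cong\O_y$.

Now $W_x=\{y\}$, so the proper map $W\to X$ is finite over an affine neighbourhood $U$ of $x$. The derived fibre of $\R p_{X*}P$ at $x$ is $\R\Gamma(Y,\O_y)=\C$, so after shrinking $U$ we have $(\R p_{X*}P)|_U\cong\O_U$. Pushforward along a finite map is exact and faithful, and therefore $P|_{U\times Y}$ is a sheaf. The coordinate ring of its scheme-theoretic support is an $\O(U)$-subalgebra of $\End_{\O(U)}(\O(U))=\O(U)$. It follows that $P|_{U\times Y}$ is the structure sheaf of the graph of a morphism $g\colon U\to Y$. Thus $\Phi$ agrees with $g_*$ on finite length sheaves supported in $U$, and in particular $g$ is injective on points.

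Let $u\in U$, and let $\varphi\colon(S,\n)\to(R,\m)$ be the induced map from $\widehat{\O}_{Y,g(u)}$ to $\widehat{\O}_{X,u}$. Since $\Phi$ identifies the extension closures of $\O_u$ and $\O_{g(u)}$, restriction along $\varphi$ is an equivalence on finite length modules. Hence every $S$-submodule of $R/\m^2$ is an $R$-submodule. Applying this to the image of $S$ shows that $\varphi$ is surjective. Also each $S/\n^k$ is the restriction of an $R$-module, so $\ker\varphi\subseteq\bigcap_k\n^k=0$. Thus $g$ is \'etale and injective on points, and so it is an open immersion.
\end{proof}

\subsection{Singular derived categories}

Put $\Dsg(X):=\Db(\coh X)/\Perf(X)$, and similarly for a noetherian ring. We enhance it by the DG quotient, and denote idempotent completion by a bar. For an isolated singular point $x\in X$, set $\cS(x):=\overline{\Dsg(\widehat{\O}_{X,x})}$. The following is due to Orlov \cite[\S2]{Orlov2}; see also \cite[1.1]{IW} for the Gorenstein case.

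\begin{thm}\label{splits}
Let $X$ be a projective variety with finitely many singular points. Taking completed stalks at the singular points gives an equivalence
\[
\overline{\Dsg(X)}\simeq\bigoplus_{x}\cS(x),
\]
induced by a DG functor. Each functor $\Dsg(\O_{X,x})\to\cS(x)$ is fully faithful.
\end{thm}

If $R$ is a Gorenstein local ring and $G,G'$ are bounded complexes of finitely generated modules, then $\Ext^j_R(G,G')\cong\Hom_{\Dsg(R)}(G,G'[j])$ for $j\gg0$. Further, each object of $\Dsg(R)$ is represented by a maximal Cohen--Macaulay module \cite{Buchweitz}, and $\Dsg(R)$ is idempotent complete if $R$ is complete. An object $G$ is \emph{rigid} if $\Hom(G,G[1])=0$. We need the following facts on hypersurfaces.

\begin{thm}\label{hyper}
Let $R$ be the local ring of a variety at a point, or its completion.\\
\t{(1)} \cite{Eisenbud}, \cite[5.12]{AB} Suppose that $R$ is a hypersurface, and let $G,G'$ be bounded complexes of finitely generated $R$-modules. Then $\Ext^j_R(G,G')$ is $2$-periodic for $j\gg 0$. If it vanishes for all $j\gg0$, then $G$ or $G'$ is perfect.\\
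\t{(2)} \cite[\S8.1]{Avramov} If the dimensions of $\Ext^j_R(\C,\C)$ are bounded, then $R$ is a hypersurface.\\
\t{(3)} \cite[5.9]{HK} Two complete isolated hypersurface singularities of the same dimension, whose DG singular derived categories are quasi-equivalent, are isomorphic.\\
\t{(4)} \cite[1.2(3)]{IW}, building on \cite{Dao}. Let $x$ be an isolated hypersurface singularity of a 3-fold $X$. Then $\O_{X,x}$ is $\Q$-factorial if and only if $\Dsg(\O_{X,x})$ has no non-zero rigid object.
\end{thm}

In (4) it is essential that neither the ring nor the category is completed.

\section{Bass series and derived equivalences}

Throughout this section $X$ and $Y$ are projective varieties of any dimension, and $\Phi=\Phi_P$ is a Fourier--Mukai equivalence between them.

\subsection{The Bass series along the kernel}

On a singular variety, Serre duality describes $F\Lotimes\DD_X$ only for perfect $F$. We need to take $F$ to be the skyscraper sheaf at a singular point, and for this an approximation is enough.

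\begin{lemma}\label{serre}
For every $F\in\Db(\coh X)$ and every $a\in\mathbb{Z}$ there is an isomorphism
\[
\tau_{\geq a}\,\Phi(F\Lotimes\DD_X)\cong\tau_{\geq a}\,(\Phi(F)\Lotimes\DD_Y).
\]
\end{lemma}
\begin{proof}
Let $A\in\Perf(X)$. By Grothendieck duality \cite{Neeman}, the object $A\Lotimes\DD_X$ represents the functor $\Hom(A,-)^*$ on $\D(X)$. The same holds for the perfect complex $\Phi(A)$ on $Y$, so
\begin{equation}\label{serreperf}
\Phi(A\Lotimes\DD_X)\cong\Phi(A)\Lotimes\DD_Y.
\end{equation}
The complexes $P$, $\DD_X$ and $\DD_Y$ are bounded, and $\R p_{Y*}$ has finite cohomological dimension. Hence there is a constant $c$ such that both $\Phi(-\Lotimes\DD_X)$ and $\Phi(-)\Lotimes\DD_Y$ send $\D^{\leq 0}(X)$ into $\D^{\leq c}(Y)$. A brutal truncation of a locally free resolution of $F$ gives a map $A\to F$, with $A$ perfect and with cone in $\D^{\leq a-c-2}(X)$. After applying either functor and then $\tau_{\geq a}$, this map becomes an isomorphism. The result now follows from \eqref{serreperf}.
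\end{proof}

\begin{thm}\label{bass}
If $(x,y)\in W$, then $I_x(t)=I_y(t)$. In particular $x\in N_X$ if and only if $y\in N_Y$.
\end{thm}
\begin{proof}
For a bounded above complex $G$ with coherent cohomology on $Y$, put
\[
\beta_y(G):=\sum_{j\in\mathbb{Z}}\dim_\C H^{-j}(G_y\Lotimes_{\O_{Y,y}}\C)\,t^j\ \in\ \mathbb{Z}((t)).
\]
This series is multiplicative on derived tensor products, and is non-zero if $G_y\neq0$. Each coefficient depends only on $\tau_{\geq a}G$ for $a\ll0$. With $R=\O_{Y,y}$ and $D=(\DD_Y)_y$, we have
\[
\R\!\Hom_R(\C,R)\cong\R\!\Hom_R(\C\Lotimes_RD,D)\cong(\C\Lotimes_RD)^*,
\]
since $\R\!\Hom_R(D,D)\cong R$ and $\R\!\Hom_R(\C,D)\cong\C$. Thus $\beta_y(\DD_Y)=I_y(t)$.

The same calculation applies on $X$. The complex $\O_x\Lotimes\DD_X$ is pushed forward from the point $x$, so it is the direct sum of its cohomologies. Writing $I_x(t)=\sum_j\mu_jt^j$, we obtain
\[
\O_x\Lotimes\DD_X\cong\bigoplus_{j\geq0}\O_x^{\oplus\mu_j}[j].
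\]
Set $E:=\Phi(\O_x)$. Since $\Phi$ preserves coproducts, \ref{serre} gives
\[
I_x(t)\,\beta_y(E)=\beta_y\bigl(\Phi(\O_x\Lotimes\DD_X)\bigr)=\beta_y(E\Lotimes\DD_Y)=\beta_y(E)\,I_y(t).
\]
By \ref{support} we have $\beta_y(E)\neq0$, and we can cancel it since $\mathbb{Z}((t))$ is a domain.
\end{proof}

\subsection{Birationality and crepancy}

\begin{thm}\label{rigid}
\t{(1)} Let $x\in X$, and suppose that the Bass series is not constant on any complete curve through $x$. This holds if $x$ is an isolated point of $N_X$. Then there are a neighbourhood $U$ of $x$ and an open immersion $g\colon U\to Y$ such that $\Phi(\O_u)$ is a shift of $\O_{g(u)}$ for all $u\in U$.\\
\t{(2)} If $N_X$ is finite and non-empty, then there is such an open immersion with $N_X\subseteq U$ and $g(N_X)=N_Y$.
\end{thm}
\begin{proof}
(1) Choose $y\in W_x$. The closed set $W^y$ contains $x$ and is connected by \ref{support}. The Bass series is constant on $W^y$ by \ref{bass}, so $W^y$ contains no complete curve through $x$. Hence $W^y=\{x\}$, and \ref{localiso} applies.\\
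(2) Apply (1) at each point of $N_X$. The point $g(u)$ is determined by $\Phi(\O_u)$, so the resulting maps glue. The glued map is injective since $\Phi$ is an equivalence, so it is an open immersion. If $y\in N_Y$, then any $x\in W^y$ lies in $N_X$ by \ref{bass}, and so $y\in W_x=\{g(x)\}$.
\end{proof}

In the situation of \ref{rigid} we write $g_\Phi\colon X\dashrightarrow Y$ for the resulting birational map. The closure of its graph is contained in $W$. To compare canonical classes we use the following form of an argument of Kawamata \cite[\S2]{Kawamata}.

\begin{lemma}\label{ktrivial}
If $x\notin N_X$, then $K_Y\cdot C=0$ for every complete curve $C\subseteq W_x$. If $y\notin N_Y$, then $K_X\cdot C=0$ for every complete curve $C\subseteq W^y$.
\end{lemma}
\begin{proof}
Let $n=\dim X$ and $E=\Phi(\O_x)$. By \ref{bass}, $Y$ is Gorenstein of dimension $n$ along $W_x$. Thus for $F=\O_x$ the two complexes in \ref{serre} are $E[n]$ and $E\otimes\omega_Y[n]$. They are bounded, so $E\cong E\otimes\omega_Y$. Let $\nu$ be the normalization of $C$, and choose a cohomology sheaf $\cH$ of $E$ whose support contains $C$. The quotient of $\nu^*\cH$ by its torsion is a non-zero vector bundle, which is unchanged by tensoring with $\nu^*\omega_Y$. Comparing degrees gives $K_Y\cdot C=0$.

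For the second assertion, apply \ref{serre} to $G=\Phi^{-1}(\O_y)$. This gives $\Phi(G\otimes\omega_X)\cong\O_y$, so $G\otimes\omega_X\cong G$, and we conclude in the same way.
\end{proof}

\begin{thm}\label{crepant}
Suppose that $N_X$ is finite and non-empty, that $X$ and $Y$ are normal and $\Q$-Gorenstein, and that $X\setminus N_X$ and $Y\setminus N_Y$ have canonical singularities. Then $g_\Phi$ is crepant.
\end{thm}
\begin{proof}
Let $U$ be as in \ref{rigid}(2), and take a common resolution $p\colon T\to X$, $q\colon T\to Y$ of $g_\Phi$. Put $K_X=p_*K_T$, $K_Y=q_*K_T$ and
\[
B:=p^*K_X-q^*K_Y.
\]
If a curve $C\subseteq T$ is contracted by $p$ to a point $x$, then $q(C)\subseteq W_x$. When $x\in N_X$ this set is a point, and otherwise \ref{ktrivial} applies. In both cases $B\cdot C=0$.

The divisor $B$ vanishes on $p^{-1}(U)=q^{-1}(g_\Phi(U))$. The coefficient in $p_*B$ of a prime divisor of $X$ disjoint from $U$ is its discrepancy over $Y$. Its centre on $Y$ avoids $N_Y$, so this discrepancy is non-negative. Hence $p_*B\geq0$, and the negativity lemma \cite[3.39]{KM} gives $B\geq 0$. The same argument with $q$ in place of $p$ gives $B\leq0$.
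\end{proof}

For surfaces this is already a reconstruction theorem.

\begin{cor}
Let $X$ be a singular normal projective $\Q$-Gorenstein surface, none of whose singular points is Gorenstein. Then every projective variety derived equivalent to $X$ is isomorphic to $X$.
\end{cor}
\begin{proof}
Let $Y$ be such a variety, and choose $\Phi$ by \ref{kernel}. For $y\notin N_Y$, the object $\Phi^{-1}(\O_y)$ is supported in the smooth locus of $X$ by \ref{bass}. Hence $\O_y$ is perfect and $y$ is a smooth point. By \ref{rigid}(2) and \ref{crepant}, $g_\Phi$ is crepant and identifies neighbourhoods of the singular loci. Exceptional curves over smooth points have positive discrepancy, so neither $g_\Phi$ nor its inverse contracts a curve. Thus $g_\Phi$ is an isomorphism.
\end{proof}

\section{Derived equivalences of terminal 3-folds}

\subsection{Singularities and $\Q$-factoriality}

We first show that a partner of a terminal 3-fold satisfies the hypotheses of \ref{crepant}.

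\begin{thm}\label{sing}
Let $X$ be a projective terminal 3-fold, and let $Y$ be a projective variety derived equivalent to $X$. Then $Y$ is a terminal 3-fold, and there is a bijection between the singular points of $X$ and $Y$ which preserves the completed local rings. Moreover $Y$ is $\Q$-factorial if and only if $X$ is.
\end{thm}
\begin{proof}
Choose a Fourier--Mukai equivalence $\Phi$ by \ref{kernel}. By \ref{bass} we have $\dim Y=3$, and $N_Y$ is empty if $N_X$ is. Otherwise \ref{rigid}(2) identifies Zariski neighbourhoods of $N_X$ and $N_Y$. It therefore remains to consider Gorenstein points. Let $x_1,\hdots,x_n$ be the Gorenstein singular points of $X$.

(i) We claim that $Y\setminus N_Y$ has finitely many singular points, and that they are hypersurfaces. Let $G,G'\in\Db(\coh X)$ be supported in $X\setminus N_X$. For $j\gg0$ the sheaf $\mathcal{E}xt^j(G,G')$ is supported at the $x_i$, so the local to global spectral sequence gives
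\begin{equation}\label{highext}
\Hom(G,G'[j])\cong\bigoplus_{i=1}^n\Ext^j_{\O_{X,x_i}}(G_{x_i},G'_{x_i})\qquad\text{for }j\gg0.
\end{equation}
By \ref{bass} this applies to the objects $G^y:=\Phi^{-1}(\O_y)$ with $y\notin N_Y$. If $y$ is singular, then $G^y$ is not perfect, so its stalk at some $x_i$ is not perfect. If $y\neq y'$ then $\Hom^*(G^y,G^{y'})=0$, so by \eqref{highext} and \ref{hyper}(1) the stalks of $G^y$ and $G^{y'}$ at a given $x_i$ cannot both be non-perfect. Hence $Y\setminus N_Y$ has at most $n$ singular points, say $y_1,\hdots,y_r$. Taking $G=G'=G^{y_k}$ in \eqref{highext}, periodicity shows that the dimensions of $\Ext^j(\O_{y_k},\O_{y_k})$ are bounded. Thus $y_k$ is a hypersurface singularity by \ref{hyper}(2).

(ii) Now \ref{splits} applies to both $X$ and $Y$. The category $\cS(x)$ is generated by the residue field as a thick subcategory, and by \ref{bass} the objects $\Phi(\O_{x_i})$ and $\Phi^{-1}(\O_{y_k})$ are supported in the Gorenstein loci. Hence $\Phi$ induces an equivalence
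\[
\bigoplus_{i=1}^n\cS(x_i)\simeq\bigoplus_{k=1}^r\cS(y_k).
\]
By \ref{hyper}(1), none of these summands contains two non-zero orthogonal objects. So for $0\neq G\in\cS(x_i)$, only one component of $\Phi(G)$ is non-zero. Applying this to direct sums shows that the component does not depend on $G$. The same holds for $\Phi^{-1}$. Thus $r=n$, and after renumbering $\Phi$ restricts to equivalences $\cS(x_i)\simeq\cS(y_i)$.

These equivalences lift to the DG enhancements, because $\Phi$ is given by a kernel. By \ref{hyper}(3) we deduce that $\widehat{\O}_{X,x_i}\cong\widehat{\O}_{Y,y_i}$. In particular each $y_i$ is an isolated compound Du Val singularity, so $Y$ is normal and terminal.

(iii) Suppose that $\O_{Y,y_i}$ is not $\Q$-factorial. By \ref{hyper}(4) there is a finitely generated $\O_{Y,y_i}$-module which is non-zero and rigid in $\Dsg(\O_{Y,y_i})$. Extend it to a coherent sheaf $M$ on $Y$, and put $G:=\Phi^{-1}(M)\in\Db(\coh X)$. The equivalence $\Phi$ identifies $\cS(x_i)$ with $\cS(y_i)$, and hence also their orthogonal complements. So it sends the component of $G$ in $\cS(x_i)$ to the component of $M$ in $\cS(y_i)$. By the last statement of \ref{splits}, the stalk $G_{x_i}$ is then a non-zero rigid object of $\Dsg(\O_{X,x_i})$. Thus $\O_{X,x_i}$ is not $\Q$-factorial, again by \ref{hyper}(4). The converse follows by exchanging $X$ and $Y$.
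\end{proof}

\subsection{Flops}

Kawamata \cite[\S4]{Kawamata} proved that a crepant birational map of $\Q$-factorial terminal 3-folds factors into flops. We need to know where the flopping curves lie, so we go through the argument.

\begin{prop}\label{factor}
Let $g\colon X\dashrightarrow Y$ be a crepant birational map of projective $\Q$-factorial terminal 3-folds, which is an open immersion on $U\subseteq X$. Then $g$ is a composition of flops whose flopping curves avoid $U$, followed by an isomorphism.
\end{prop}
\begin{proof}
Since $g$ is crepant and both sides are terminal, $g$ is an isomorphism in codimension one. Let $H_Y$ be a general very ample divisor on $Y$, with strict transform $H$ on $X$.

Let $C$ be an irreducible curve with $H\cdot C<0$. Then $g$ is not defined at any point of $C$, since otherwise the strict transform of a general member of $|H_Y|$ would miss that point. Hence $C\cap U=\emptyset$, and there are only finitely many such curves. Let $\Gamma\subseteq X\times Y$ be the graph of $g$. By Zariski's main theorem its fibres over $C$ have positive dimension, so $\Gamma$ contains an irreducible surface $S$ mapping onto $C$. The image of $S$ in $Y$ is not a point, and it is not a surface because $g^{-1}$ contracts no divisor. Thus $S=C\times C'$ for a curve $C'\subseteq Y$. The pullbacks of $K_X$ and $K_Y$ to $\Gamma$ are numerically equivalent, and evaluating them on $C\times\{\mathrm{pt}\}$ gives $K_X\cdot C=0$.

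Suppose that $H$ is not nef. The cone $\overline{\mathrm{NE}}(X)$ is generated by its $H$-non-negative part and the finitely many curves above, so one of these curves spans an extremal ray. For small $\varepsilon>0$ the pair $(X,\varepsilon H)$ is klt and the ray is $(K_X+\varepsilon H)$-negative, so it can be contracted \cite[3.7]{KM}. The contracted curves are $H$-negative. Hence this is a flopping contraction whose exceptional locus avoids $U$. Its flop exists and is again projective, $\Q$-factorial and terminal \cite{Kollar}. We replace $X$ by the flop and repeat. Every sequence of $H$-flops is finite \cite[6.19]{KM}, so eventually $H$ is nef.

When $H$ is nef, the negativity lemma shows that $H$ and $H_Y$ have the same pullback to a common resolution. Since $H_Y$ is ample, $g$ is a morphism. It is small and $Y$ is $\Q$-factorial, so it is an isomorphism.
\end{proof}

Next we pass from flops to equivalences. Chen \cite[1.1, 4.2]{Chen} proved that for a flop $X\to Z\leftarrow X^+$ of quasi-projective Gorenstein terminal 3-folds, the kernel $\O_{X\times_ZX^+}$ gives an equivalence of bounded derived categories of coherent sheaves. Singularities away from the flopping curves do not affect this.

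\begin{prop}\label{glue}
Let $X\stackrel{f}{\to}Z\leftarrow X^+$ be a Gorenstein flop of projective $\Q$-factorial terminal 3-folds. Then $\O_{X\times_ZX^+}$ is the kernel of a Fourier--Mukai equivalence $\Psi\colon\D(X)\to\D(X^+)$.
\end{prop}
\begin{proof}
The open sets $Z_0:=Z\setminus f(N_X)$ and $Z_1:=Z\setminus f(\Exc f)$ cover $Z$. Put $Z_2:=Z_0\cap Z_1$. Let $j_k$ denote the inclusion of the preimage of $Z_k$, in either $X$ or $X^+$, and let $\Psi_k$ be the functor between these preimages defined by the restricted kernel. By base change,
\[
j_k^*\Psi\cong\Psi_kj_k^*\qquad\text{and}\qquad\Psi\,\R j_{k*}\cong\R j_{k*}\Psi_k.
\]
The functors $\Psi_1$ and $\Psi_2$ come from isomorphisms of varieties. By Chen's theorem $\Psi_0$ is an equivalence on bounded coherent complexes. As in \ref{kernel}, it is then an equivalence on perfect complexes, and so on unbounded derived categories.

It follows by adjunction that $\Psi$ is bijective on $\Hom(F,\R j_{k*}G)$ for all $F$ and $G$, and that every object $\R j_{k*}G'$ of $\D(X^+)$ lies in the image of $\Psi$. On both varieties, each object $F$ fits into a Mayer--Vietoris triangle
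\[
F\to\R j_{0*}j_0^*F\oplus\R j_{1*}j_1^*F\to\R j_{2*}j_2^*F\to F[1].
\]
The triangles on $X$ show that $\Psi$ is fully faithful, and those on $X^+$ then show that it is essentially surjective.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a projective $\Q$-factorial terminal 3-fold which is not Gorenstein. For a projective variety $Y$, the following are equivalent.\\
\t{(1)} $\Db(\coh X)\simeq\Db(\coh Y)$.\\
\t{(2)} $Y$ is a $\Q$-factorial terminal 3-fold, and there is a crepant birational map $X\dashrightarrow Y$ which is an open immersion on a neighbourhood of $N_X$.\\
\t{(3)} $Y$ is obtained from $X$ by a finite sequence of Gorenstein flops.
\end{thm}
\begin{proof}
(1)$\Rightarrow$(2) By \ref{sing}, $Y$ is a $\Q$-factorial terminal 3-fold. Choose $\Phi$ by \ref{kernel}. The set $N_X$ is finite and non-empty, so $g_\Phi$ has the required properties by \ref{rigid}(2) and \ref{crepant}.\\
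(2)$\Rightarrow$(3) Apply \ref{factor}, with $U$ the given neighbourhood of $N_X$. The first flop is Gorenstein since its curves avoid $U$. A flop of a Gorenstein terminal 3-fold is Gorenstein \cite[2.4]{Kollar}, so after this flop all non-Gorenstein points still lie in $U$. By induction every flop in the sequence is Gorenstein.\\
(3)$\Rightarrow$(1) This follows from \ref{glue} and \ref{kernel}.
\end{proof}

To treat a single flop we need the following standard observation.

\begin{lemma}\label{undefined}
Let $f\colon X\to Z$ and $f^+\colon X^+\to Z$ be small birational morphisms of normal projective varieties. Let $D$ be a $\Q$-Cartier divisor on $X$ such that $-D$ is $f$-ample and its strict transform $D^+$ is $\Q$-Cartier and $f^+$-ample. Then $\alpha:=(f^+)^{-1}\circ f$ is not defined at any point of $\Exc f$.
\end{lemma}
\begin{proof}
Choose $k>0$ and a Cartier divisor $L$ on $Z$ such that $kD^++f^{+*}L$ is very ample. If $\alpha$ is defined at $x\in\Exc f$, then the strict transform of a general member of this linear system misses $x$. Hence $(kD+f^*L)\cdot C\geq0$ for a curve $C$ through $x$ contracted by $f$. This contradicts $D\cdot C<0$.
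\end{proof}

\begin{cor}\label{oneflop}
Let $X\to Z\leftarrow X^+$ be a flop of projective $\Q$-factorial terminal 3-folds. There is a Fourier--Mukai equivalence $\D(X)\to\D(X^+)$ with kernel supported on $X\times_ZX^+$ if and only if the flop is Gorenstein.
\end{cor}
\begin{proof}
($\Leftarrow$) is \ref{glue}.\\
($\Rightarrow$) We may assume that $N_X\neq\emptyset$. If $\Phi$ is such an equivalence, then the graph of $g_\Phi$ lies in $X\times_ZX^+$, so $g_\Phi$ is the flop. By \ref{rigid}(2) it is defined at every point of $N_X$. Hence $N_X$ is disjoint from the flopping curves by \ref{undefined}.
\end{proof}

\section{Minimal models that are not derived equivalent}\label{examplesection}

Let $u,v,z$ be the coordinates of weight one on $\mathbb{P}(1,1,1,2,2)$, and $s,w$ those of weight two. Let $A$ be a general form of degree $7$, and let $B$ be general among the forms of degree $6$ in which $w^3$ does not occur. Put
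\[
Z:=\{uA+sB=0\},\qquad \Pi:=\{u=s=0\}\cong\mathbb{P}(1,1,2),\qquad o:=(0:0:0:0:1)\in\Pi .
\]
We will compare the two varieties
\[
X:=\Proj_Z\bigoplus_{k\geq0}\O_Z(-k\Pi)\qquad\text{and}\qquad X^+:=\Proj_Z\bigoplus_{k\geq0}\O_Z(k\Pi).
\]

\begin{lemma}\label{geometry}
\t{(1)} $X$ and $X^+$ are minimal 3-folds of general type, with small morphisms to their common canonical model $Z$. Each is smooth apart from four points of type $\frac12(1,1,1)$, two of which lie on the exceptional curve over $o$.\\
\t{(2)} Every automorphism of $Z$ preserves $\Pi$.
\end{lemma}
\begin{proof}
(1) The linear system defining $Z$ contains $u^8$ and $s^4$. By Bertini's theorem, the affine cone over $Z$ is therefore singular only where $u=s=A=B=0$. The linear systems of $A|_\Pi$ and $B|_\Pi$ have $o$ as their only base point, so the two curves meet transversally away from $o$. Their intersection number on $\Pi$ is $7\cdot6/2=21$. On the chart $w=1$ they have general leading terms of orders one and two, so $o$ contributes $2/2=1$. This leaves $20$ points. At each of them $u,s,A,B$ are local coordinates, so these points are nodes of $Z$. Near a node, $X$ and $X^+$ are the two small resolutions.

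On the singular line $u=v=z=0$ of the ambient space, the equation of $Z$ is $s^2$ times a general quadratic form in $s,w$. Hence, apart from $o$, the line meets $Z$ in two points of type $\frac12(1,1,1)$, and these do not lie on $\Pi$.

Near $o$, the variety $Z$ is the quotient of the chart $\widetilde{Z}=\{w=1\}$ by the involution which negates $u,v,z$ and fixes $s$. The function $A$ is odd, with $\partial A/\partial v\neq0$ at the origin. The function $B$ is even, and its linear part is a non-zero multiple of $s$. The blowup of the ideal $(u,s)$ on $\widetilde Z$ has charts
\[
s=us',\quad A+s'B=0\qquad\text{and}\qquad u=su',\quad u'A+B=0,
\]
and its fibre over the origin is $\mathbb{P}^1$. On the first chart the derivative in $v$ is non-zero along this curve, and at the origin of the second chart the derivative in $s$ is non-zero. So the blowup is a small resolution over the origin, and near $o$ its quotient is $X$. The involution negates $s'$ and $u'$, so its fixed points on the curve are the origins of the two charts. Local coordinates there are $(u,z,s')$ and $(u',v,z)$, all of which are odd. This gives two points of type $\frac12(1,1,1)$.

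Near the origin, the divisor of $u$ on $\widetilde Z$ is the sum of $\{u=s=0\}$ and $\{u=B=0\}$. Hence $X^+$ is locally the quotient of the blowup of $(u,B)$. We may use $B$ as an even local coordinate in place of $s$, and then the same calculation applies with $s$ and $B$ exchanged.

Thus $X$ and $X^+$ are projective and small over $Z$. They have only terminal quotient singularities, so they are $\Q$-factorial. The cone over $Z$ is normal, and adjunction gives $K_Z=\O_Z(8-7)=\O_Z(1)$. Hence $K_X$ and $K_{X^+}$ are nef and big, and the canonical ring of both is $\C[u,v,z,s,w]/(uA+sB)$.

(2) An automorphism of $Z$ is induced by a graded automorphism of the canonical ring. It permutes the $20$ nodes, since these are the Gorenstein singular points of $Z$. The nodes lie on the curve $\{B=0\}\subseteq\Pi$, which is irreducible by Bertini's theorem, and which meets a curve of degree at most two in at most $2\cdot6/2=6$ points. So a form of degree at most two which vanishes at the nodes vanishes on $\Pi$. Since $u$ and $s$ are such forms, $\Pi$ is the common zero locus of the forms of degree at most two vanishing at the nodes. It is therefore preserved.
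\end{proof}

\begin{thm}\label{example}
The birational minimal 3-folds $X$ and $X^+$ are not derived equivalent.
\end{thm}
\begin{proof}
Suppose that they are. By \ref{kernel} and \ref{rigid}(2), there is a birational map $g\colon X\dashrightarrow X^+$ which is defined at every point of $N_X$. It induces an automorphism $\varphi$ of the canonical model $Z$. By \ref{geometry}(2), $\varphi$ preserves $\Pi$, so it lifts to an automorphism $\varphi^+$ of $X^+$. Then $(\varphi^+)^{-1}\circ g$ is the natural map $X\dashrightarrow X^+$ over $Z$, and it is defined at every point of $N_X$. By \ref{geometry}(1), two of these points lie on the exceptional curve over $o$. This contradicts \ref{undefined}, applied to the strict transform of $\Pi$.
\end{proof}

\begin{remark}
The canonical covering stacks of $X$ and $X^+$ are derived equivalent by \cite{Kawamata}, and $\overline{\Dsg(X)}\simeq\overline{\Dsg(X^+)}$ by \ref{splits}. Thus neither of these categories distinguishes the two minimal models, although $\Db(\coh)$ does.
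\end{remark}

\end{document}
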